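\documentclass[a4paper,11pt]{article}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[parfill]{parskip}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{defi}{Definition}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{nota}{Notation}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\sF}{\mathsf F}
\newcommand{\sE}{\mathsf E}
\newcommand{\sB}{\mathsf B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cV}{\mathcal V}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\bb}{\mathbb B}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\title{Point-particle limit of the Yang-Mills-Higgs system toward the Lorentz and Coulomb laws for magnetic monopoles via a modulated stress-energy method}
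\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We derive the laws of motion of magnetic monopoles from the $SU(2)$ Yang-Mills-Higgs equations without Higgs potential, as the size of the cores tends to zero. In an external field, monopoles and dyons of any speed follow the relativistic Lorentz law, with a mass proportional to the Higgs field. Without external field, slow monopoles and antimonopoles follow Newton's equations with the force predicted by Manton in 1977: like charges do not interact, and opposite charges attract with twice the Coulomb force. Both results hold on any bounded interval of the relevant time scale before a collision. The proofs rest on a modulated stress-energy tensor and, for the second one, on a compactness argument.
\end{abstract}

\tableofcontents

\section{Introduction}
We study the motion of solitons for the $SU(2)$ Yang-Mills-Higgs (YMH) system without potential on $(3+1)$-dimensional Minkowski spacetime,
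\begin{equation}\label{YMH}
\begin{cases}
D^\alpha F_{\alpha\beta}=\eps^{-1}[\Phi,D_\beta\Phi],\\
D^\alpha D_\alpha\Phi=0.
\end{cases}
\end{equation}
The Higgs field $\Phi$ and the potential $A$ take values in $\mathfrak{su}(2)$, identified with $\R^3$ equipped with the scalar product $\la\cdot,\cdot\ra$ and the cross product $[\cdot,\cdot]$. We have set
\[
D_\alpha=\partial_\alpha+\eps^{-1}[A_\alpha,\cdot\,],\qquad F_{\alpha\beta}=\partial_\alpha A_\beta-\partial_\beta A_\alpha+\eps^{-1}[A_\alpha,A_\beta].
\]
The solitons of \eqref{YMH} are the magnetic monopoles of 't Hooft and Polyakov \cite{tH,Po} and the dyons of Julia and Zee \cite{JZ}, in the Prasad-Sommerfield limit \cite{PS}. Their cores have size $\eps$. We let $\eps$ tend to $0$ and obtain two limiting systems.

The first one describes a soliton in an external Maxwell field $\sF$, with dual $\tilde\sF$, and an external Higgs field of modulus $\sigma$. If the magnetic and electric charges are proportional to $\cos\theta$ and $\sin\theta$, the four-velocity $u$ satisfies
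\begin{equation}\label{Lor}
u^0\frac{d}{dt}(\sigma u^\beta)=(\cos\theta\,\tilde\sF+\sin\theta\,\sF)^{\beta\gamma}u_\gamma-\partial^\beta\sigma,\qquad u^\beta u_\beta=-1 .
\end{equation}
The second one describes $N$ slow monopoles with charges $k_j\in\mathbb Z\setminus\{0\}$ moving in their own field. In the time $\tau=\sqrt\eps\,t$, it reads
\begin{equation}\label{New}
m_j\ddot z_j=-\nabla_{z_j}\cV(z),\qquad m_j=4\pi|k_j|,\qquad \cV(z)=4\pi\sum_{j<l}\frac{k_jk_l-|k_jk_l|}{|z_j-z_l|}.
\end{equation}

Both laws are classical in physics. The force in \eqref{New} was found by Manton \cite{Ma} through a formal analysis of accelerating monopoles, and the force law for dyons is derived formally in \cite{BLL}. The closest rigorous result is Stuart's justification \cite{St} of the geodesic approximation. It concerns slow motion near the moduli space of static monopoles, so it allows neither charges of both signs, nor external fields, nor relativistic speeds. To our knowledge, neither \eqref{Lor} nor \eqref{New} has been derived from \eqref{YMH} before. Results on other solitons are discussed in Section \ref{sec:concl}.

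Our starting point is the modulated stress-energy method of Salvi \cite{Sa1,Sa2}, who introduced it for the semi-classical limit of Klein-Gordon and Klein-Gordon-Maxwell fields. He contracts a modulated stress-energy tensor with the four-velocity of the limiting fluid, and the rest mass is removed by means of the conserved Noether current. We apply this scheme to particles, with a topological current in place of the Noether current.

\subsection{Physical context}
\begin{nota}
The metric is $\mathrm{diag}(-1,1,1,1)$. A two-form $G$ has electric part $E_i=G_{i0}$ and magnetic part $B_i=\frac12\epsilon_{ikl}G_{kl}$. Its dual $\tilde G$ has parts $(B,-E)$. We put
\[
G^\theta=\cos\theta\,\tilde G+\sin\theta\,G,\qquad G^\perp=\cos\theta\,G-\sin\theta\,\tilde G,
\]
so that $G^\theta$ is the dual of $G^\perp$. The symbols $\cdot$ and $\times$ act on space indices. In a product of two $\mathfrak{su}(2)$-valued fields, such as $E\times B$, the contraction $\la\cdot,\cdot\ra$ is understood. The norm $\|\cdot\|_*$ is the dual norm of $W^{1,\infty}(\R^3)$. Constants in $\lesssim$, $\approx$ and $O(\cdot)$ do not depend on $\eps$ or on the solution of \eqref{YMH}.
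\end{nota}

The change of variables $(t,x)\mapsto(t,x)/\eps$ reduces \eqref{YMH} to the case $\eps=1$. Our results therefore concern one fixed theory, observed at distances much larger than the cores. Static monopoles solve Bogomolny's equation $B=\pm D\Phi$ \cite{Bo}. If $|\Phi|\to\sigma$ at infinity, a monopole of charge $k$ has magnetic flux $4\pi\eps k$ and energy $4\pi\eps|k|\sigma$. The Higgs field is massless, and so it carries a long-range force.

A \emph{background} is a smooth pair $(\sigma,\sF)$ on $[0,T]\times\R^3$ such that $\Box\sigma=0$, $\sigma>0$, $\sF$ solves the vacuum Maxwell equations, and $\sigma$, $1/\sigma$, $\partial\sigma$, $\sF$ are bounded. It defines an exact abelian solution of \eqref{YMH}. We denote the parts of $\sF$ by $\sE,\sB$. The \emph{relative fields} are
\begin{equation}\label{rel}
n=\Phi/\sigma,\qquad G=F-\sF n,\qquad P_\alpha=\sigma D_\alpha n .
\end{equation}
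From now on $E,B$ are the parts of $G$, and $P=(P_1,P_2,P_3)$. We introduce the stress-energy tensor and the electric and magnetic currents
\begin{gather*}
T_{\alpha\beta}=\la G_{\alpha\mu},G_\beta{}^\mu\ra+\la P_\alpha,P_\beta\ra-g_{\alpha\beta}\big(\tfrac14\la G_{\mu\nu},G^{\mu\nu}\ra+\tfrac12\la P_\mu,P^\mu\ra\big),\\
J^e_\beta=\sigma^{-1}\la G_{\beta\alpha},P^\alpha\ra,\qquad J^m_\beta=\sigma^{-1}\la \tilde G_{\beta\alpha},P^\alpha\ra .
\end{gather*}
The energy and momentum densities are
\[
e=T^{00}=\tfrac12(|E|^2+|B|^2+|P_0|^2+|P|^2),\qquad \Pi=(T^{0i})_i=E\times B-P_0P .
\]
All these densities are gauge invariant.

\subsection{Modulated energy method}
The modulated energy method, which originates in \cite{Br}, measures the distance to a given solution of the limiting system by a functional built from conserved quantities. Let $x_1(t),\dots,x_N(t)$ be trajectories whose four-velocities $u_j$ solve \eqref{Lor} on $[0,T]$ with angles $\theta_j$. Assume that their mutual distances are at least $10R$, with $R>0$. Put $y_j=x-x_j(t)$, $d=\min_j|y_j|$ and $\bb_j(r)=\{|y_j|<r\}$.

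A dyon with angle $\theta$ and four-velocity $u$ is characterized by the vanishing of
\[
W(\theta,u)=\big(G^\theta_{\beta\alpha}u^\alpha-P_\beta,\ G^\perp_{\beta\alpha}u^\alpha\big)_{0\le\beta\le3}.
\]
Our modulated energy is
\begin{equation}\label{H}
\cH(t)=\sum_j\int_{\bb_j(R)}|W(\theta_j,u_j)|^2dx+\int_{\R^3}\min(d,1)^2e\,dx .
\end{equation}
It is small compared with $\eps$ when the energy sits near the points $x_j(t)$ and has the form of moving dyons. We do not differentiate $\cH$ itself. As in \cite{Sa2}, we find an equivalent functional attached to a well-chosen frame (\textbf{coercivity property}), and we prove a Gronwall inequality for that functional (\textbf{propagation property}).

\subsection{Assumptions on the initial data}
All initial data are smooth and satisfy the Gauss law, which is the component $\beta=0$ of \eqref{YMH}.

\begin{defi}\label{def:1}
Let $m_j>0$ and $0<\omega\le1$. The data are well-prepared for \eqref{Lor} with precision $\omega$ if, at $t=0$ and for all $j$,
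\[
\cH\le\eps\omega^2,\qquad \Big|\int_{\bb_j(R)}e\,dx-\eps m_j\sigma(x_j)u_j^0\Big|\le\eps\omega .
\]
\end{defi}

\begin{defi}\label{def:2}
Take $\sigma=1$ and $\sF=0$. Let $z(\tau)$ solve \eqref{New}, with energy $\mathcal E=\frac12\sum m_j|\dot z_j|^2+\cV(z)$. A family of data is well-prepared for \eqref{New} if $1-|\Phi|\in L^6(\R^3)$, if
\begin{equation}\label{en}
\int e\,dx\le\eps\sum_jm_j+\eps^2(\mathcal E+o(1)),
\end{equation}
and if, at $t=\tau=0$, the following limits hold for the norm $\|\cdot\|_*$ as $\eps\to0$:
\begin{equation}\label{conv}
\frac e\eps\to\sum_jm_j\delta_{z_j},\qquad \frac{P\cdot B}\eps\to4\pi\sum_jk_j\delta_{z_j},\qquad \frac\Pi{\eps^{3/2}}\to\sum_jm_j\dot z_j\delta_{z_j}.
\end{equation}
\end{defi}

Such data exist, see Proposition \ref{prop:data}.

\subsection{Outline of the paper}
\begin{itemize}
\item Section \ref{sec:main} states the theorems and explains the proofs.
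\item Sections \ref{sec:ymh} and \ref{sec:part} collect the properties of the field equations and of the particle systems.
\item Section \ref{sec:mod} defines the modulated stress-energy.
\item Section \ref{sec:data} constructs well-prepared data.
\item Sections \ref{sec:p1} and \ref{sec:p2} prove the two theorems.
\item Section \ref{sec:concl} lists the limitations and reviews related work.
\item Appendix \ref{app} proves a quantization lemma for the magnetic flux.
\end{itemize}

\section{Main results}\label{sec:main}

\begin{thm}[Lorentz law]\label{th1}
Fix a background, solutions $(x_j,u_j)$ of \eqref{Lor} that do not meet on $[0,T]$, and numbers $m_j>0$. There is a constant $C$ with the following property. For every $\eps\in(0,1)$ and all data that are well-prepared with precision $\omega$:
\begin{enumerate}
\item[i)] the system \eqref{YMH} has a smooth solution on $[0,T]$, and $\cH(t)\le C\cH(0)$;
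\item[ii)] for all $t\in[0,T]$,
\begin{gather*}
\Big\|\frac{T^{\alpha\beta}}\eps-\sum_jm_j\sigma\frac{u_j^\alpha u_j^\beta}{u_j^0}\delta_{x_j(t)}\Big\|_*\le C\omega,\\
\Big\|\frac{(J^m,J^e)}\eps-\sum_jm_j(\cos\theta_j,\sin\theta_j)\frac{u_j}{u_j^0}\delta_{x_j(t)}\Big\|_*\le C\omega .
\end{gather*}
\end{enumerate}
\end{thm}

\begin{thm}[Manton's force]\label{th2}
Let $z$ be a solution of \eqref{New} without collision on $[0,S]$, and take well-prepared data. Then \eqref{YMH} has a global smooth solution, and the limits \eqref{conv} hold at time $t=\tau/\sqrt\eps$, uniformly in $\tau\in[0,S]$. Moreover, let $\Psi=\Phi/\max(|\Phi|,\frac12)$ and $y_j=x-z_j(\tau)$. For every $r>0$, the fields
\[
\frac E\eps,\qquad\frac{P_0}\eps,\qquad\frac B\eps-\sum_jk_j\frac{y_j}{|y_j|^3}\Psi,\qquad\frac P\eps-\sum_j|k_j|\frac{y_j}{|y_j|^3}\Psi
\]
tend to $0$ in $L^2(\{\min_j|y_j|>r\})$, uniformly in $\tau$.
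\end{thm}

\subsection{Comment}
In Theorem \ref{th1} the background is not small, and the speeds are arbitrary below the speed of light. For unit magnetic charges we construct data with $\omega=O(\sqrt\eps)$. The theorem also identifies the emitted radiation. Indeed, the two-form $\mathsf G$ of Proposition \ref{prop:bal} solves the linear Maxwell equations with sources $J^e,J^m$. If $\omega\to0$ and $\mathsf G/\eps$ converges in distributions at $t=0$, then $\mathsf G/\eps$ converges to the solution with the limiting point sources.

In Theorem \ref{th2} the force is produced by the solitons themselves. In units of the core, the distances are of order $\eps^{-1}$ and the times are of order $\eps^{-3/2}$. This covers, for instance, any fixed number of revolutions of a monopole-antimonopole pair on a Kepler ellipse.

The hypotheses of both theorems involve only the energy space. The data need not be close to any particular soliton profile, and a charge $k_j$ may be carried by a cluster. We use no spectral property of the linearized operator.

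\subsection{Idea of the proof}
The background has an energy much larger than $\eps$, and it must be subtracted exactly. The choice \eqref{rel} achieves this: the divergence of $T$ is a quadratic form in $(G,P)$ with bounded coefficients. For a unit timelike field $U$, Bogomolny's identity then shows that $-T^{\alpha\beta}U_\beta-\sigma(J^m)^\alpha$ is a causal vector of size $|W|^2$. Its time component plays the role of the modulated energy density of \cite{Sa2}.

The time derivative contains three terms that are only linear in $W$. The first one vanishes on the trajectory precisely because of \eqref{Lor}. The second one is removed by letting $U$ contract at the same rate as the core, whose size is $\eps/\sigma$. The third one is removed by adding a multiple of the electric current. What remains is absorbed by the weight $d^2$ in \eqref{H}. Quadratic weights of this kind appear in Jerrard's work on timelike minimal surfaces \cite{Je2} and in \cite{FLS}.

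For Theorem \ref{th2}, the energy has to be known up to $o(\eps^2)$, and no global Bogomolny identity is available when both signs are present. We first show that the energy outside the cores is $O(\eps^2)$. As in \cite{Sa2}, a bound at this order gives compactness, and from it we obtain a sharp lower bound. We conclude by comparing the excess energy with the error in the momenta, following the scheme used for planar vortices in \cite{CJ,Je1,Li}.

\section{Yang-Mills-Higgs system}\label{sec:ymh}
Put $\ell_\alpha=\partial_\alpha\log\sigma$ and $\ell=(\ell_1,\ell_2,\ell_3)$. We substitute \eqref{rel} in \eqref{YMH}, in the Bianchi identity and in $[D_\alpha,D_\beta]n=\eps^{-1}[G_{\alpha\beta},n]$. Since the background solves the free equations, we obtain
\begin{equation}\label{sys}
\begin{aligned}
D\cdot E&=\eps^{-1}[\Phi,P_0]-\sigma^{-1}\sE\cdot P,&
D_0E&=D\times B+\eps^{-1}[\Phi,P]+\sigma^{-1}(P\times\sB-P_0\sE),\\
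D\cdot B&=-\sigma^{-1}\sB\cdot P,&
D_0B&=-D\times E-\sigma^{-1}(P\times\sE+P_0\sB),\\
D_0P_0&=D\cdot P-\ell_0P_0+\ell\cdot P,&
D_0P&=DP_0-\eps^{-1}[E,\Phi]+\ell_0P-P_0\ell .
\end{aligned}
\end{equation}
The components of the currents are
\begin{equation}\label{cur}
\sigma(\rho_m,j_m)=(P\cdot B,\ E\times P-P_0B),\qquad \sigma(\rho_e,j_e)=(P\cdot E,\ P\times B-P_0E).
\end{equation}

\begin{prop}\label{prop:bal}
The real two-form $\mathsf G=\la n,G\ra+\frac12(|n|^2-1)\sF$, with parts $\mathsf G_E,\mathsf G_B$, satisfies
\begin{equation}\label{Max}
\dv\mathsf G_B=\rho_m,\quad \partial_t\mathsf G_B+\curl\mathsf G_E=-j_m,\quad \dv\mathsf G_E=\rho_e,\quad \curl\mathsf G_B-\partial_t\mathsf G_E=j_e .
\end{equation}
In particular, $J^m$ and $J^e$ are divergence free. Moreover,
\begin{equation}\label{divT}
\partial_\alpha T^{\alpha\beta}=\sF^{\beta\gamma}J^e_\gamma+\tilde\sF^{\beta\gamma}J^m_\gamma-\ell^\beta\la P^\gamma,P_\gamma\ra .
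\end{equation}
\end{prop}

\begin{proof}
Differentiate $\mathsf G$ and use the first two lines of \eqref{sys}. The brackets are orthogonal to $n$. The terms containing $\sF$ cancel, because $\frac12\partial_\alpha|n|^2=\sigma^{-1}\la n,P_\alpha\ra$. This gives \eqref{Max}.

Next, multiply the four evolution equations by $E,B,P_0,P$ and add them. The singular terms cancel, since $\la E,[\Phi,P]\ra=\la P,[E,\Phi]\ra$. We are left with
\begin{equation}\label{dte}
\partial_te+\dv\Pi=\sE\cdot j_e+\sB\cdot j_m+\ell_0(|P|^2-|P_0|^2).
\end{equation}
This is the component $\beta=0$ of \eqref{divT}. It holds in every Lorentz frame, so \eqref{divT} follows.
\end{proof}

\begin{prop}\label{prop:ex}
Smooth data satisfying the Gauss law give rise to a global smooth solution. If $e(0)\in L^1$, then $e\in C([0,T],L^1)$ and $\int e(t)\le e^{Ct}\int e(0)$. If $\sigma=1$ and $\sF=0$, then $\int e$ is conserved and the condition $1-|\Phi|\in L^6$ persists.
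\end{prop}

\begin{proof}
Eardley and Moncrief \cite{EM} prove the following. If $A,\Phi\in H^{s+1}$ and $F_{i0},D_0\Phi\in H^s$, with $s\ge1$ an integer, satisfy the Gauss law, then there is a unique global solution in the temporal gauge, with the same regularity.

Given smooth data, cut them off outside a ball of radius $L$. Restore the Gauss law by adding a radial electric field that vanishes in the ball. This field solves a linear differential equation along each ray and decays like $|x|^{-2}$, so it lies in every $H^s$. By finite speed of propagation, the resulting solutions patch together as $L\to\infty$.

The right-hand side of \eqref{dte} is $O(e)$, and $|\Pi|\le e$. Integration inside and outside light cones gives the statements on $e$. It also allows us to test the balance laws with bounded Lipschitz functions. Finally, when $\sigma=1$, Kato's inequality $|\partial_\alpha|\Phi||\le|P_\alpha|$ shows that $|\Phi|(t)-|\Phi|(0)\in H^1\subset L^6$.
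\end{proof}

\section{Point-particle systems}\label{sec:part}
In \eqref{Lor}, the derivative $\frac d{dt}(\sigma u)$ is bounded. Solutions therefore exist on all of $[0,T]$, and $u^0$ stays bounded. In the rest frame of $u$, the spatial part of \eqref{Lor} reads
\begin{equation}\label{rest}
\sigma a=\sB-\nabla\sigma,
\end{equation}
where $a$ is the proper acceleration and $\sB$ is the magnetic part of $\sF^\perp$. The system \eqref{New} conserves $\mathcal E$, and its solutions exist until the first collision.

\begin{lem}\label{lem:U}
There are a smooth unit future timelike field $U$, equal to $\partial_t$ outside $\bigcup_j\bb_j(R)$, and smooth functions $\lambda_j$ vanishing on the $j$-th trajectory, with the following property. On that trajectory $U=u_j$ and, in the rest frame of $u_j$,
\begin{equation}\label{jet}
\partial_0U_k=a_k,\qquad\partial_iU_k=-\ell_0\delta_{ik},\qquad\sigma\partial_i\lambda_j=\sE_i,
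\end{equation}
where $\sE$ is the electric part of $\sF^\perp$, for the angle $\theta_j$.
\end{lem}

\begin{proof}
Let $M(t)$ be the linear map that sends $u_j$ to $u_j^0\frac d{dt}u_j$ and equals $-(u_j^\alpha\ell_\alpha)\mathrm{Id}$ on $u_j^\perp$. The field $u_j(t)+M(t)(0,y_j)$ has differential $M$ on the trajectory. The range of $M$ is orthogonal to $u_j$, so normalizing the field does not change this differential. Interpolate with $\partial_t$ in a small tube and normalize again to obtain $U$.

Set $\lambda_j=\sigma^{-1}y_j^i\,\sF^\perp_{i\beta}u_j^\beta$, with the coefficients evaluated at $(t,x_j(t))$. On the trajectory, its differential is the covector $\sigma^{-1}\sF^\perp_{\alpha\beta}u_j^\beta$, because both agree on spatial vectors and vanish on $u_j$.
\end{proof}

\section{Modulated stress-energy method}\label{sec:mod}
Put $J^\theta=\cos\theta\,J^m+\sin\theta\,J^e$ and $J^\perp=\cos\theta\,J^e-\sin\theta\,J^m$. The substitution $(G,\sF)\mapsto(G^\perp,\sF^\perp)$ turns $(J^m,J^e)$ into $(J^\theta,J^\perp)$. It leaves unchanged both $T$ and the right-hand side of \eqref{divT}. Pointwise computations thus reduce to the case $\theta=0$. For dyons this is the duality argument of \cite{CPNS}.

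\begin{lem}\label{lem:alg}
Let $u$ be a unit future timelike vector with $u^0\le C$, and let $W=W(\theta,u)$. In the rest frame of $u$, write $J^\theta=(\rho,j)$. In that frame,
\begin{equation}\label{alg}
\begin{gathered}
e=\sigma\rho+\tfrac12|W|^2,\qquad\Pi=\sigma j+O(|W|^2),\qquad T^{ii}=e-|P|^2+O(|W|^2),\\
|T^{ik}|+|\Pi|+|j|+|J^\perp|\lesssim|W|\sqrt e .
\end{gathered}
\end{equation}
In the original frame,
\begin{equation}\label{pos}
-T^{0\beta}u_\beta\approx e,\qquad -T^{0\beta}u_\beta-\sigma(J^\theta)^0\approx|W|^2 .
\end{equation}
\end{lem}

\begin{proof}
Take $\theta=0$ and put $w=B-P$ in the rest frame. There $|W|^2=|w|^2+|E|^2+|P_0|^2$. By \eqref{cur},
\[
e-\sigma\rho=\tfrac12|W|^2,\qquad\Pi-\sigma j=E\times w+P_0w .
\]
We also have $P\times B=P\times w$ and
\[
T^{ik}=\la P_i,P_k\ra-\la B_i,B_k\ra+\tfrac12\delta_{ik}(|B|^2-|P|^2)+O(|E|^2+|P_0|^2).
\]
These formulas give \eqref{alg}. For a unit vector $\nu\in\R^3$,
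\[
\nu\cdot(E\times w+P_0w)=E\cdot(w\times\nu)+P_0\,(\nu\cdot w)\le(|E|^2+|P_0|^2)^{1/2}|w|\le\tfrac12|W|^2 .
\]
Hence $(e-\sigma\rho,\Pi-\sigma j)$ is future causal, and so is $(e,\Pi)$. The time components of a future causal vector in two frames with bounded relative Lorentz factor are comparable. This proves \eqref{pos}.
\end{proof}

\begin{defi}
Let $0<r\le R$ and $\kappa_j=(1-|y_j|^2/r^2)_+^3$. The modulated current and the modulated energy in the frame of $U$ are
\[
\cJ^\alpha=-\sigma^{-1}T^{\alpha\beta}U_\beta-\sum_j\kappa_j\big(J^{\theta_j}+\lambda_jJ^{\perp}\big)^\alpha,\qquad H_U=\int_{\R^3}\cJ^0dx .
\]
In the $j$-th term, $J^\perp$ is taken for the angle $\theta_j$.
\end{defi}

\section{Compatibility of the assumptions on the initial data}\label{sec:data}
This section is not used in the proofs of the theorems. The construction is a gluing in the spirit of \cite{JT}.

\begin{prop}\label{prop:data}
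If $\cos\theta_j\neq0$ and $m_j=4\pi/|\cos\theta_j|$ for all $j$, then for small $\eps$ there are data satisfying Definition \ref{def:1} with $\omega=O(\sqrt\eps)$. For any nonzero integers $k_j$ and any solution of \eqref{New}, there are data satisfying Definition \ref{def:2}.
\end{prop}

\begin{proof}
\emph{The cores.} For $\eps=1$ and $\hat x=x/|x|$, the solution of \cite{PS} is
\[
A_i=-\Big(1-\frac{|x|}{\sinh|x|}\Big)[\hat x,\partial_i\hat x],\qquad\Phi_0=\pm\Big(\coth|x|-\frac1{|x|}\Big)\hat x .
\]
One choice of sign gives $B=D\Phi_0$. Then $\Phi=\Phi_0/\cos\theta$ and $A_0=\tan\theta\,\Phi_0$ define a dyon, with $B=\cos\theta\,D\Phi$ and $E=\sin\theta\,D\Phi$.

By scaling, boosting and translating, we obtain an exact solution with Higgs field $\sigma_jn^j$, where $\sigma_j=\sigma(0,x_j(0))$. It is centered at $x_j(0)$, satisfies $W(\theta_j,u_j(0))=0$, and has energy $\eps m_j\sigma_ju_j^0$. We mark its fields at $t=0$ with the superscript $j$, and we put $\hat n=n^j/|n^j|$.

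The fields $E^j,B^j,P_0^j,P^j$ are $O(\eps(\eps+|y_j|)^{-2})$, and $1-|n^j|\lesssim\eps(\eps+|y_j|)^{-1}$. The components of these fields orthogonal to $\hat n$ are $O(\eps^{-1}e^{-c|y_j|/\eps})$, and so is $D\hat n$ for $|y_j|\ge\eps/2$. After an exponentially small modification, the core is abelian for $|y_j|\ge R/2$. There $D\hat n=0$ and $B^j=\mathbf b^j\hat n$, where $\mathbf b^j=O(\eps|y_j|^{-2})$ is divergence free on $\R^3\setminus\{x_j\}$ and has flux $\pm4\pi\eps$.

\emph{The connection.} Let $\mathbf b=\sB+\sum_j\mathbf b^j$. Its fluxes lie in $4\pi\eps\mathbb Z$. Hence, outside the balls $\bb_j(R/2)$, there is a connection with magnetic field $\mathbf b\hat n$ and $D\hat n=0$.

Let $\beta=\max_j\sup_{\bb_j(R)}|\mathbf b-\mathbf b^j|$. In $\bb_j(R)$, choose $a_j$ with $\curl a_j=\mathbf b-\mathbf b^j$ and $|a_j|\lesssim\beta|y_j|$. Put $A=A^j+a_j\Xi$, where $\Xi$ is $\hat n$ cut off smoothly for $|y_j|\le\eps$. On the shells, the two abelian connections have the same curvature, so they are gauge equivalent. We glue them, and the resulting bundle over $\R^3$ is trivial. In $\bb_j(R)$ the magnetic field is
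\begin{equation}\label{glue}
B^j+(\mathbf b-\mathbf b^j)\Xi+O(\beta e^{-c|y_j|/\eps}),
\end{equation}
and the term $a_j\Xi$ does not affect the derivatives of multiples of $\hat n$.

\emph{The Gauss law.} Suppose that a provisional pair $(E,P_0)$ satisfies the first equation of \eqref{sys} up to a smooth error $\mathcal R\in L^{6/5}$. Since $\|\alpha\|_{L^6}\lesssim\|D\alpha\|_{L^2}$, the Lax-Milgram theorem and elliptic regularity give a smooth solution of
\[
-D\cdot D\alpha+\eps^{-2}[\Phi,[\alpha,\Phi]]=\mathcal R .
\]
Adding $(D\alpha,\eps^{-1}[\alpha,\Phi])$ to $(E,P_0)$ removes the error. This correction is $O(\|\mathcal R\|_{L^{6/5}})$ in $L^2$.

\emph{Data for Definition \ref{def:1}.} Take $n=n^j$ in $\bb_j(R/2)$ and $n=\hat n$ outside the balls $\bb_j(R)$, and interpolate the modulus in between. Put $\Phi=\sigma n$. Provisionally, take $(E,P_0)=\sum_j\chi_j(E^j,P_0^j)$, where $\chi_j$ is a cutoff between $R/2$ and $R$.

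Each core satisfies its own Gauss law. The error comes from $a_j$, from $\sigma-\sigma_j=O(|y_j|)$, from $\sE\cdot P$ and from the cutoffs. The bounds above give
\[
|\mathcal R|\lesssim\sum_j\eps(\eps+|y_j|)^{-2}\mathbf 1_{\bb_j(R)},
\]
which is $O(\eps)$ in $L^{6/5}$. After correction, $(G,P)$ differs from the $j$-th core by $O(\eps)$ in $L^2(\bb_j(R))$, and it is $O(\eps)$ in $L^2$ outside the balls. Thus $\cH(0)=O(\eps^2)$, and the energy in $\bb_j(R)$ is correct up to $O(\eps^{3/2})$.

\emph{Data for Definition \ref{def:2}.} Assume first that $k_j=\pm1$. Take cores at rest at the points $z_j(0)$, with $B^j=k_jP^j$, so that $\beta=O(\eps)$. Put $\Phi=\hat n\prod_l|n^l|$ and, provisionally,
\[
(E,P_0)=\sqrt\eps\sum_j\chi_j\big(B^j\times\dot z_j,\ -\dot z_j\cdot P^j\big).
\]
Without cutoff, this pair satisfies the Gauss law of the core, because $D\times B^j=-\eps^{-1}[n^j,P^j]$. The bound on $\mathcal R$ now gains a factor $\sqrt\eps$, so the correction is $O(\eps^{3/2})$.

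Since $|B^j\times\dot z_j|^2+|\dot z_j\cdot P^j|^2=|\dot z_j|^2|P^j|^2$, the kinetic energy is $\frac12\eps^2\sum m_j|\dot z_j|^2+o(\eps^2)$. The limits \eqref{conv} follow in the same way.

Let $b_C=\sum k_ly_l/|y_l|^3$ and $\phi_C=-\sum1/|y_l|$. Outside the balls, $\eps^{-1}(B,P)-(b_C,\nabla\phi_C)\hat n$ tends to $0$ in $L^2$. By \eqref{glue}, $\eps^{-1}(B-k_jP)-(b_C-k_j\nabla\phi_C)\hat n$ tends to $0$ in $L^2(\bb_j(R))$. The flux of $\la\hat n,B\ra$ through the spheres outside the core is exactly $4\pi\eps k_j$. So the static identities \eqref{exp} and \eqref{Q} below apply, and they give the potential energy $\eps\sum m_j+\eps^2\cV(z)+o(\eps^2)$.

For general $k_j$, place $|k_j|$ unit charges of the same sign and the same velocity within distance $\varrho$ of $z_j(0)$. Like charges do not contribute to $\cV$, so the energy $\mathcal E$ of this configuration converges to the required one as $\varrho\to0$. A diagonal argument concludes.
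\end{proof}

\section{Proof of Theorem \ref{th1}}\label{sec:p1}
Existence is given by Proposition \ref{prop:ex}. In $\bb_j(R)$ we write $W=W(\theta_j,U)$. Since $U-u_j=O(d)$, we have $|W-W(\theta_j,u_j)|\lesssim d\sqrt e$. Hence $W$ may replace $W(\theta_j,u_j)$ in \eqref{H}, up to constants.

\subsection{Proof of coercivity property}
\begin{prop}
If $r$ is small enough, then $H_U\approx\cH$ on $[0,T]$.
\end{prop}

\begin{proof}
Outside the balls $\bb_j(r)$, we have $\cJ^0\approx e$ by \eqref{pos}. In $\bb_j(r)$,
\[
\sigma\cJ^0=\kappa_j\big(-T^{0\beta}U_\beta-\sigma(J^{\theta_j})^0\big)+(1-\kappa_j)\big(-T^{0\beta}U_\beta\big)-\sigma\kappa_j\lambda_j(J^\perp)^0 .
\]
By \eqref{pos} and $|W|^2\lesssim e$, the sum of the first two terms is comparable to $|W|^2+(1-\kappa_j)e$, with constants independent of $r$. Moreover $1-\kappa_j\approx d^2/r^2$. By \eqref{alg}, the last term is at most
\[
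Cd\,|W|\sqrt e\le Cr\big(|W|^2+(1-\kappa_j)e\big).
\]
It is absorbed when $r$ is small. We fix such an $r$.
\end{proof}

\subsection{Proof of propagation property}
\begin{prop}
We have $|\frac d{dt}H_U|\lesssim\cH$.
\end{prop}

\begin{proof}
We have $\frac d{dt}H_U=\int\partial_\alpha\cJ^\alpha dx$. By Proposition \ref{prop:bal}, $|\partial_\alpha\cJ^\alpha|\lesssim e$ everywhere, which is enough outside the balls $\bb_j(r)$.

Fix a point of $\bb_j(r)$. Rotate so that $\theta_j=0$, and use a constant Lorentz frame in which $U=\partial_t$ at this point. Write $\kappa=\kappa_j$ and $\lambda=\kappa_j\lambda_j$. Since $U$ has unit length, $\partial_\alpha U_0=0$ at the point. By \eqref{dte} and the conservation of the currents,
\begin{align*}
\sigma\partial_\alpha\cJ^\alpha={}&-\Pi^k\partial_0U_k-T^{ik}\partial_iU_k-e\ell_0-\Pi\cdot\ell+\sE\cdot j_e+\sB\cdot j_m+\ell_0(|P|^2-|P_0|^2)\\
&-\sigma(\rho_m\partial_0\kappa+j_m\cdot\nabla\kappa)-\sigma(\rho_e\partial_0\lambda+j_e\cdot\nabla\lambda).
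\end{align*}
Using the first line of \eqref{alg}, we regroup this as
\begin{align*}
\sigma\partial_\alpha\cJ^\alpha={}&-j_m^k\,(\sigma\partial_0U_k+\partial_k\sigma-\sB_k)-T^{ik}(\partial_iU_k+\ell_0\delta_{ik})+j_e\cdot(\sE-\sigma\nabla\lambda)\\
&-\sigma\rho_e\partial_0\lambda-\sigma j_m\cdot\nabla\kappa-\sigma\rho_m\partial_0\kappa+O(|W|^2).
\end{align*}
The three expressions in parentheses are components of smooth tensor fields. They vanish on the trajectory, by \eqref{rest} and \eqref{jet}, so they are $O(d)$. The same holds for $\partial_0\lambda$ and $\nabla\kappa$. By \eqref{alg}, the first five terms are therefore $O(d|W|\sqrt e)$.

For the sixth term, note that $u_j^\alpha\partial_\alpha\kappa=0$. Hence $\partial_0\kappa=(U-u_j)^\alpha\partial_\alpha\kappa=O(d^2)$. Altogether,
\[
|\partial_\alpha\cJ^\alpha|\lesssim|W|^2+d^2e ,
\]
and the proposition follows by integration.
\end{proof}

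\subsection{Sum up}
Gronwall's lemma gives $\cH(t)\lesssim\cH(0)\le\eps\omega^2$, which is i). Proposition \ref{prop:ex} gives $\int e\lesssim\eps$.

Let $\rho_j=(J^{\theta_j})^0$ in the original frame, and $W_j=W(\theta_j,u_j)$. By \eqref{alg}, in $\bb_j(R)$,
\[
\Big|T^{\alpha\beta}-\sigma\rho_j\frac{u_j^\alpha u_j^\beta}{u_j^0}\Big|+\Big|J^{\theta_j}-\rho_j\frac{u_j}{u_j^0}\Big|+|J^\perp|\lesssim|W_j|\sqrt e .
\]
The integrals of $|W_j|\sqrt e$ over $\bb_j(R)$ and of $\min(d,1)e$ over $\R^3$ are $O(\sqrt{\eps\cH})=O(\eps\omega)$. This proves ii) with $m_j$ replaced by $q_j(t)/\eps$, where $q_j=\int\kappa_j\rho_j\,dx$.

At $t=0$, Definition \ref{def:1} then gives $q_j=\eps m_j+O(\eps\omega)$. Finally, since $u_j^\alpha\partial_\alpha\kappa_j=0$,
\[
|\dot q_j|=\Big|\int(J^{\theta_j})^\alpha\partial_\alpha\kappa_j\,dx\Big|\lesssim\int_{\bb_j(r)}d\,|W_j|\sqrt e\,dx\lesssim\cH\lesssim\eps\omega^2 .
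\]
Theorem \ref{th1} is proved.\qed

\section{Proof of Theorem \ref{th2}}\label{sec:p2}
Here $\sigma=1$ and $\sF=0$, so that $G=F$ and $P_\alpha=D_\alpha\Phi$. The balls $\bb_j(r)$ are now centered at the points $z_j$. We fix $R$ such that their mutual distances are at least $10R$ on $[0,S]$. We set
\begin{gather*}
s_j=\operatorname{sign}k_j,\qquad W_j=(B-s_jP,E,P_0),\qquad v=1-|\Phi|,\qquad K=\tfrac12\int(|E|^2+|P_0|^2),\\
\Omega(r)=\R^3\setminus\bigcup_j\bb_j(r),\qquad\Lambda(r)=\int_{\Omega(r)}e\,dx .
\end{gather*}
Then $e=s_jP\cdot B+\frac12|W_j|^2$, $|\Phi-\Psi|\le|v|$ and $|D\Psi|\le2|P|$. Since $v\in L^6$ and $|\nabla v|\le|P|$, the Sobolev and trace inequalities give, for $R\le r\le3R$,
\begin{equation}\label{sob}
\|v\|_{L^6(\Omega(r))}^2+\|v\|^2_{L^4(\partial\Omega(r))}\lesssim\Lambda(r),\qquad\|v\|^2_{L^6(\R^3)}\lesssim\int e .
\end{equation}
Let $\zeta_j$ be a radial cutoff equal to $1$ on $\bb_j(2R)$ and to $0$ outside $\bb_j(3R)$, with values in $[0,1]$. Put $\zeta=\sum\zeta_j$.

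\subsection{Proof of coercivity property}
In this subsection the time is fixed, and we assume
\begin{equation}\label{hyp}
\int e\le\eps\sum_jm_j+C_1\eps^2,\qquad\Lambda(R)\le\delta\eps,\qquad\Big|\int_{\bb_j(R)}P\cdot B-4\pi\eps k_j\Big|\le\delta\eps .
\end{equation}
All bounds, including the terms $o(1)$, are uniform over such configurations with centers in a fixed bounded set.

\begin{lem}\label{lem:apriori}
There is $\delta\in(0,1)$ such that, for small $\eps$, \eqref{hyp} implies
\begin{equation}\label{apriori}
\Lambda(3R/2)+K+\sum_j\int_{\bb_j(4R)}|W_j|^2\lesssim\eps^2,\qquad\int\zeta_je=\eps m_j+O(\eps^2).
\end{equation}
Moreover,
\begin{equation}\label{exp}
\int e=\eps\sum_jm_j+K+\eps^2\cQ^\eps+O(\eps^3),
\end{equation}
where
\[
\eps^2\cQ^\eps=\int\frac{1-\zeta}2(|B|^2+|P|^2)+\sum_j\int\frac{\zeta_j}2|B-s_jP|^2+\sum_js_j\int v\,\la\Psi,B\ra\cdot\nabla\zeta_j .
\]
\end{lem}

\begin{proof}
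\emph{Step 1: the flux.} Let $N_j(r)$ be the flux of $\la\Psi,B\ra$ through $\partial\bb_j(r)$. We have $\dv\la\Psi,B\ra=D\Psi\cdot B$ and $\dv\la\Phi,B\ra=P\cdot B$. So the fluxes of both fields vary by $O(\Lambda(R))$ for $r\in[R,3R]$. By \eqref{sob}, their averages over $r$ differ by $O(\Lambda(R))$. Hence $|N_j(r)-4\pi\eps k_j|\le\pi\eps$ if $\delta$ is small. Lemma \ref{lem:quant} then gives, for $R\le r\le3R$,
\begin{equation}\label{flux}
|N_j(r)-4\pi\eps k_j|\lesssim\big(\eps+\Lambda(r)^{1/2}\big)\Big(\Lambda(r)+\int_{\partial\bb_j(r)}e\Big).
\end{equation}

\emph{Step 2: the exterior energy.} Let $Z$ be the maximum of $(r-R)^3\Lambda(r)$ on $[R,2R]$, attained at $r=R+2h$. We claim that $Z\lesssim\eps^2$.

We may assume $Z>\eps^2$, which forces $h\gtrsim\eps^{1/3}$. Put $X=\Lambda(R+2h)\le\eps$. By maximality, $\Lambda(R+h)\le8X$. Choose $r\in(R+h,R+2h)$ such that $\int_{\partial\Omega(r)}e\le8X/h$.

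For $0<\eta\le\frac12$, let $\Theta$ be the projection of $\Phi$ on the ball of radius $1-\eta$ of $\mathfrak{su}(2)$. Then
\[
|D\Theta|\le|P|,\qquad|\Theta-(1-\eta)\Psi|\le(v-\eta)_+\le v^2/\eta .
\]
Thus $e\ge s_j\,B\cdot D\Theta=s_j\dv\la\Theta,B\ra$. Integrating over $\bb_j(r)$ and using \eqref{sob} and \eqref{flux}, we get
\[
\int_{\bb_j(r)}e\ge(1-\eta)\eps m_j-C\eta^{-1}X^{3/2}h^{-1/2}-C(\eps+X^{1/2})X/h .
\]
The last term is $O(\eps^{1/6}X)$. We subtract these inequalities from the first one in \eqref{hyp}. For small $\eps$ this gives
\[
X\lesssim\eps^2+\eta\eps+\eta^{-1}X^{3/2}h^{-1/2}.
\]
The choice $\eta=X^{3/4}\eps^{-1/2}h^{-1/4}=O(\eps^{1/6})$ yields $X\lesssim\eps^2+\eps^{1/2}X^{3/4}h^{-1/4}$. Hence $X\lesssim\eps^2/h$, and $Z=8h^3X\lesssim\eps^2$. In particular $\Lambda(3R/2)\lesssim\eps^2$.

\emph{Step 3: the expansion.} We have $\Phi-\Psi=-v\Psi+O(v^2)$. By \eqref{sob}, \eqref{flux} and Step 2,
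\[
\int\zeta_jP\cdot B=-\int\la\Phi,B\ra\cdot\nabla\zeta_j=4\pi\eps k_j+\int v\,\la\Psi,B\ra\cdot\nabla\zeta_j+O(\eps^3).
\]
Writing $\frac12(|B|^2+|P|^2)=\frac12|B-s_jP|^2+s_jP\cdot B$ under the weight $\zeta_j$, we obtain \eqref{exp}. The last sum in $\eps^2\cQ^\eps$ is $O(\eps^2)$, and the other terms are nonnegative. The remaining bounds in \eqref{apriori} follow.
\end{proof}

For measures $\mu_j$ supported in $\overline{\bb_j(3R/2)}$, define the Coulomb fields and the interaction energy
\begin{gather*}
\phi_j=-\frac1{4\pi|x|}*\mu_j,\qquad\phi_C=\sum_j\phi_j,\qquad b_C=\sum_js_j\nabla\phi_j,\\
\cV[\mu]=\sum_{j<l}(s_js_l-1)\iint\frac{d\mu_j(x)\,d\mu_l(x')}{4\pi|x-x'|}.
\end{gather*}
We apply this to $\mu_j^\eps=\eps^{-1}e\mathbf 1_{\bb_j(3R/2)}dx$, whose mass is $m_j+O(\eps)$. The distance to the corresponding Coulomb fields is measured by
\[
\cD=\frac12\int_{\Omega(3R)}\Big|\frac B\eps-b_C^\eps\Psi\Big|^2+\Big|\frac P\eps-\nabla\phi_C^\eps\,\Psi\Big|^2dx .
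\]

\begin{lem}\label{lem:sharp}
Under \eqref{hyp}, we have $\cQ^\eps\ge\cV[\mu^\eps]+\cD-o(1)$.
\end{lem}

\begin{proof}
It suffices to prove the inequality along a subsequence of any sequence of configurations with $\eps\to0$. We may assume that the centers converge and that $\mu_j^\eps\rightharpoonup\mu_j$.

\emph{Step 1: compactness.} Put
\begin{equation}\label{bphi}
b^\eps=\frac{\la\Phi,B\ra}\eps,\qquad\phi^\eps=\frac{|\Phi|^2-1}{2\eps},\qquad\text{so that}\quad\dv b^\eps=\frac{P\cdot B}\eps,\quad\nabla\phi^\eps=\frac{\la\Phi,P\ra}\eps .
\end{equation}
On $\Omega(3R/2)$, the fields $b^\eps$, $\nabla\phi^\eps$, $\phi^\eps$ differ by $O(\eps)$ in $L^1_{loc}$ from
\[
\la\Psi,B\ra/\eps,\qquad\la\Psi,P\ra/\eps,\qquad-v/\eps .
\]
These are bounded in $L^2$, $L^2$ and $L^6\cap\dot H^1$ respectively.

In $\bb_j(3R)$, the field $b^\eps-s_j\nabla\phi^\eps=\la\Phi,B-s_jP\ra/\eps$ is bounded in $L^{3/2}$. It differs by $O(\sqrt\eps)$ in $L^1$ from $\la\Psi,B-s_jP\ra/\eps$, which is bounded in $L^2$. Thus $\Delta\phi^\eps$ is the sum of a bounded term in $L^1$ and the divergence of a bounded term in $L^{3/2}$. As $\phi^\eps$ is controlled on the outer shell, elliptic regularity shows that $\phi^\eps$, $\nabla\phi^\eps$ and $b^\eps$ are bounded in $L^{5/4}_{loc}(\R^3)$.

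Let $b,\phi$ be weak limits. By \eqref{apriori}, $\dv b=\sum s_j\mu_j$. Set $b'=b-b_C$ and $\phi'=\phi-\phi_C$, so that $\dv b'=0$. In $\bb_j(3R)$, the field $b_C-s_j\nabla\phi_C$ is smooth, because $\phi_j$ cancels. Hence $b'-s_j\nabla\phi'\in L^2(\bb_j(3R))$. Taking the divergence gives $\phi'\in H^1_{loc}(\bb_j(3R))$. We conclude that $b',\nabla\phi'\in L^2(\R^3)$ and $\phi'\in L^6(\R^3)$.

\emph{Step 2: the limiting functional.} Define
\[
\cQ=\int\frac{1-\zeta}2(|b|^2+|\nabla\phi|^2)+\sum_j\int\frac{\zeta_j}2|b-s_j\nabla\phi|^2-\sum_js_j\int\phi\,b\cdot\nabla\zeta_j .
\]
We claim that
\begin{equation}\label{Q}
\cQ=\cV[\mu]+\frac12\int_{\R^3}|b'|^2+|\nabla\phi'|^2 .
\end{equation}
Keep $b',\phi'$ fixed, and convolve each $\mu_j$ with a radial mollifier of radius less than $R/4$. By the mean value property, neither side changes. So we may assume that the $\mu_j$ are smooth. Then
\[
\cQ=\frac12\int(|b|^2+|\nabla\phi|^2)-\sum_js_j\int b\cdot\nabla(\zeta_j\phi)=\frac12\int(|b|^2+|\nabla\phi|^2)+\sum_j\int\phi\,d\mu_j .
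\]
The terms linear in $(b',\phi')$ vanish, since $\dv b'=0$ and $\Delta\phi_C=\sum\mu_j$. The terms without $(b',\phi')$ add up to $\frac12\int|b_C|^2-\frac12\int|\nabla\phi_C|^2=\cV[\mu]$. This proves \eqref{Q}.

\emph{Step 3: passage to the limit.} The last sum in $\cQ^\eps$ converges to that in $\cQ$, because $-v/\eps\to\phi$ strongly in $L^2$ on the shells. On the balls $\bb_j(3R)$, we use $|\Psi|\le1$ and weak lower semicontinuity. On $\Omega(3R)$ we write
\[
\frac12\Big|\frac B\eps\Big|^2-\frac12\Big|\frac B\eps-b^\eps_C\Psi\Big|^2=b_C^\eps\cdot\frac{\la\Psi,B\ra}\eps-\frac12|b_C^\eps|^2|\Psi|^2 .
\]
Here $b_C^\eps\to b_C$ strongly in $L^2$ and $|\Psi|\to1$ in measure. The integral thus tends to $\frac12\int_{\Omega(3R)}(|b|^2-|b'|^2)$. The same computation applies to $P$. Therefore
\[
\liminf(\cQ^\eps-\cD)\ge\cQ-\frac12\int_{\Omega(3R)}(|b'|^2+|\nabla\phi'|^2)\ge\cV[\mu]=\lim\cV[\mu^\eps].\qedhere
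\]
\end{proof}

\subsection{Proof of propagation property}
We now use the time $\tau=\sqrt\eps\,t$ and the centers $z_j(\tau)$. By \eqref{en} and conservation of energy, the first condition in \eqref{hyp} holds at all times, with $C_1=|\mathcal E|+1$. By \eqref{conv}, the other two hold strictly at $\tau=0$ when $\eps$ is small. Let $[0,S_\eps]\subset[0,S]$ be the largest interval on which \eqref{hyp} holds. The estimates below are uniform on this interval.

Let $\chi_j$ be a radial cutoff equal to $1$ on $\bb_j(3R)$ and to $0$ outside $\bb_j(4R)$. We modulate in the frame $\partial_t+V\cdot\nabla$, where $V=\sqrt\eps\sum\chi_j\dot z_j$. Define
\begin{gather*}
\cK=\frac1{2\eps^2}\int|E-B\times V|^2+|P_0+V\cdot P|^2,\qquad p_j=\eps^{-3/2}\int\chi_j\Pi-m_j\dot z_j,\\
\xi_j=\eps^{-1}\int\chi_jy_je,\qquad I_j=\eps^{-1}\int\chi_j|y_j|^2e,\qquad Y=\sum_j(|p_j|+|\xi_j|+I_j).
\end{gather*}
By \eqref{conv}, $Y(0)\to0$.

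\begin{prop}
As $\eps\to0$, we have $\sup_{[0,S_\eps]}(Y+\cK+\cD)\to0$.
\end{prop}

\begin{proof}
\emph{Step 1: energy.} In $\bb_j(4R)$ we have $|B\times V|^2+|V\cdot P|^2=|V|^2e+O(|V|^2|W_j|\sqrt e)$. Expanding the squares in $\cK$ and using \eqref{apriori}, we find
\[
\cK=\eps^{-2}K-\sum_j\dot z_j\cdot p_j-\frac12\sum_jm_j|\dot z_j|^2+o(1).
\]
By Taylor's formula, $\cV[\mu^\eps]=\cV(z)+O(Y)+o(1)$. Combining \eqref{en}, \eqref{exp} and Lemma \ref{lem:sharp}, we obtain
\begin{equation}\label{KD}
\cK+\cD\le\cV(z)-\cV[\mu^\eps]-\sum_j\dot z_j\cdot p_j+o(1)\lesssim Y+o(1).
\end{equation}

\emph{Step 2: positions.} For a test function $g$ of $y_j$, the law $\partial_te+\dv\Pi=0$ gives
\begin{equation}\label{mom}
\frac d{d\tau}\,\eps^{-1}\int ge=\eps^{-3/2}\int\nabla g\cdot(\Pi-\sqrt\eps\,\dot z_je).
\end{equation}
By \eqref{apriori}, the region $\Omega(3R)$ contributes $O(\sqrt\eps)$. In $\bb_j(3R)$,
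\begin{equation}\label{PiV}
\Pi-Ve=(E-B\times V)\times B-(P_0+V\cdot P)P+O(|V||W_j|\sqrt e).
\end{equation}
Taking $g=\chi_jy_j$ and then $g=\chi_j|y_j|^2$, we get
\begin{equation}\label{xi}
\dot\xi_j=p_j+o(1),\qquad|\dot I_j|\lesssim(\cK I_j)^{1/2}+o(1).
\end{equation}

\emph{Step 3: momenta.} The law $\partial_t\Pi^i+\partial_kT^{ik}=0$ gives
\[
\dot p_j^i+m_j\ddot z_j^i=\eps^{-2}\int T^{ik}\partial_k\chi_j+o(1).
\]
The integrand is supported in $\Omega(3R)$, where the integral of $\eps^{-2}(|E|^2+|P_0|^2)$ is $O(\cK)+o(1)$. We expand the rest of $T^{ik}$ around the Coulomb fields. With
\[
\Sigma^{ik}(b,\phi)=\partial_i\phi\,\partial_k\phi-b_ib_k+\tfrac12\delta_{ik}(|b|^2-|\nabla\phi|^2),
\]
we obtain
\[
\eps^{-2}\int T^{ik}\partial_k\chi_j=\int\Sigma^{ik}(b_C^\eps,\phi_C^\eps)\,\partial_k\chi_j+L_j^i+O(\cK+\cD)+o(1).
\]
Here $L_j$ is the integral over the shell of a linear expression in $\la\Psi,B\ra/\eps-b^\eps_C$ and $\la\Psi,P\ra/\eps-\nabla\phi_C^\eps$. Its coefficients are products of $\nabla\chi_j$ with $b_C^\eps$ or $\nabla\phi_C^\eps$. In particular $L_j=O(1)$.

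Since $b_C^\eps$ is curl free, $\partial_k\Sigma^{ik}=\partial_i\phi\,\Delta\phi-b_i\dv b$. After integration by parts the self-force cancels, and the main term equals
\[
\sum_{l\ne j}(s_js_l-1)\int\partial_i\phi_l^\eps\,d\mu_j^\eps=-\partial_{z_j^i}\cV(z)+O(Y)+o(1).
\]
By \eqref{New},
\begin{equation}\label{p}
\dot p_j=L_j+O(Y+\cK+\cD)+o(1).
\end{equation}

\emph{Step 4: the linear term.} We show that $\sup_{\tau\le S_\eps}|\int_0^\tau L_j|\to0$. It suffices to argue along subsequences. We may assume that $S_\eps\to S_*$ and, since $L_j$ is bounded, that $S_*>0$.

We have $\|\Pi\|_{L^1}\lesssim\eps^{3/2}$. By \eqref{mom}, after extraction, $\mu_j^\eps(\tau)$ converges weakly to some $\mu_j(\tau)$, locally uniformly in $\tau\in[0,S_*)$. The Coulomb fields then converge uniformly on the shells.

The bounds in Step 1 of Lemma \ref{lem:sharp} are uniform in $\tau$. So the fields \eqref{bphi} have weak limits $b,\phi$ on $(0,S_*)\times\R^3$. By \eqref{Max} and the equation for $\Phi$,
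\[
\curl b^\eps=\sqrt\eps\,\partial_\tau\frac{\la\Phi,E\ra}\eps+\frac{P\times B-P_0E}\eps,\qquad\Delta\phi^\eps=\eps\,\partial_\tau^2\phi^\eps+\frac{|P|^2-|P_0|^2}\eps .
\]
By \eqref{apriori}, $\la\Phi,E\ra/\eps$ is bounded in $L^1_{loc}$. Since $P\times B=P\times(B-s_jP)$, the last term of the first equation is $O(\sqrt\eps)$ in $L^1$. The last term of the second equation converges to $\sum\mu_j$. Thus
\[
\curl b=0,\qquad\dv b=\sum_js_j\mu_j,\qquad\Delta\phi=\sum_j\mu_j .
\]
It follows that $b-b_C$ and $\phi-\phi_C$ are harmonic in $x$. Near infinity they belong to $L^2$ and $L^6$ respectively, so they vanish.

Consequently, the two fields on which $L_j$ depends linearly tend weakly to $0$ in $L^2$ of the spacetime shell. Hence $L_j\rightharpoonup0$. Its primitives are uniformly Lipschitz, so they converge uniformly.

\emph{Step 5.} By \eqref{KD}, \eqref{xi}, \eqref{p} and Step 4, we have $Y(\tau)\le C\int_0^\tau Y+o(1)$. Gronwall's lemma and \eqref{KD} conclude.
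\end{proof}

\subsection{Sum up}
Since $I_j\to0$, \eqref{apriori} shows that, uniformly on $[0,S_\eps]$,
\[
\Lambda(R)=o(\eps),\qquad\int_{\bb_j(R)}P\cdot B=4\pi\eps k_j+o(\eps).
\]
The last two conditions in \eqref{hyp} are therefore strict at $S_\eps$ when $\eps$ is small. By continuity, $S_\eps=S$.

The first two limits in \eqref{conv} follow from $I_j\to0$ and \eqref{apriori}. The third one follows from \eqref{PiV} and $\cK\to0$. The convergence of the fields on $\Omega(3R)$ follows from $\cK+\cD\to0$ and $\mu_j^\eps\rightharpoonup m_j\delta_{z_j}$. Since $R$ can be taken arbitrarily small, Theorem \ref{th2} is proved.\qed

\section{Conclusion}\label{sec:concl}
We have obtained the Lorentz law and Manton's force as consequences of the Yang-Mills-Higgs equations. The results have the following limitations.
\begin{itemize}
\item The Higgs potential is zero. With a potential, the pointwise identity of Lemma \ref{lem:alg} is no longer saturated by the monopole.
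\item Collisions are excluded. In particular, we say nothing about annihilation.
\item In Theorem \ref{th1}, the mutual forces and the radiation reaction are of lower order and are not captured.
\item Theorem \ref{th2} has no rate of convergence, and it concerns purely magnetic charges.
\end{itemize}

We end with a short review of related results.
\begin{itemize}
\item[--] For monopoles of one sign, $\cV=0$ and \eqref{New} is free motion. The finer dynamics at bounded separation is the subject of \cite{St}. The static attraction between a monopole and an antimonopole enters Taubes' construction of non-minimal critical points \cite{Ta}. Theorem \ref{th2} gives the corresponding dynamics.
\item[--] Long and Stuart \cite{LS} derive the Lorentz law for non-topological solitons of the nonlinear Klein-Gordon-Maxwell system. They work at small coupling and use a modulation analysis around a stable profile. In our setting there is no small coupling, and a finite fraction of the energy of the soliton lies in its gauge field.
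\item[--] For planar vortices, laws of motion are proved in \cite{Je1,Li} for the wave equation and in \cite{GS} for the abelian Higgs model. Relativistic walls and strings are shown to follow timelike minimal surfaces in \cite{Je2,CzJ}. These works treat scalar or abelian theories.
\item[--] In \cite{Sa1,Sa2}, the stress-energy tensor is modulated around a smooth fluid. Here the limit is a sum of Dirac masses. The frame is prescribed only along curves, and the freedom in extending it is what removes the linear terms.
\end{itemize}

\appendix
\section{Quantization of the magnetic flux}\label{app}
The integrality of the total charge of a finite energy configuration is proved in \cite{Gr}. We need a quantitative version on a sphere on which $\Phi$ may vanish. We keep the notation of Section \ref{sec:p2}, and all norms are taken on the sphere.

\begin{lem}\label{lem:quant}
Let $\mathcal S$ be a sphere with radius in $[R,3R]$ and unit normal $\nu$. For every smooth pair $(A,\Phi)$,
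\[
\operatorname{dist}\Big(\int_{\mathcal S}\la\Psi,B\ra\cdot\nu,\ 4\pi\eps\mathbb Z\Big)\le C_R\,(\eps+\|v\|_{L^4})\big(\|B\|_{L^2}^2+\|P\|_{L^2}^2+\|v\|_{L^4}^2\big).
\]
\end{lem}

\begin{proof}
The left-hand side is at most $2\pi\eps$, so we may assume that $\|P\|_{L^2}+\|v\|_{L^4}$ is small. The set $\mathcal Z=\mathcal S\cap\{|\Phi|<\frac12\}$ has area $O(\|v\|_{L^4}^4)$.

By Sard's theorem and the coarea formula, $|\Phi|$ has a regular value $c\in(\frac14,\frac12)$ on $\mathcal S$ whose level set $\Gamma$ satisfies
\[
\operatorname{length}\Gamma\lesssim\int_{\mathcal Z}|P|\lesssim\|v\|_{L^4}^2,\qquad\int_\Gamma|P|\lesssim\|P\|_{L^2}^2 .
\]
The set $\Gamma$ is a finite union of disjoint closed curves. By the isoperimetric inequality, each curve bounds a small disc, and any two of these discs are nested or disjoint. Let $O_i$ be the maximal ones, and let $O$ be their union. Its area is $O(\|v\|_{L^4}^4)$.

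The set $\mathcal S\setminus\overline O$ is connected, does not meet $\Gamma$, and has larger area than $\mathcal Z$. Hence $|\Phi|>c$ there. On this set, $\hat n=\Phi/|\Phi|$ satisfies 't Hooft's identity \cite{tH}:
\begin{equation}\label{tHooft}
\la\hat n,F_{ik}\ra-\eps\la\hat n,[D_i\hat n,D_k\hat n]\ra=\partial_i\la\hat n,A_k\ra-\partial_k\la\hat n,A_i\ra-\eps\la\hat n,[\partial_i\hat n,\partial_k\hat n]\ra .
\end{equation}
The last term is $-\eps$ times the pull-back by $\hat n$ of the area form of the unit sphere.

The holonomy around $\partial O_i$ lies within distance $C\eps^{-1}\int_{O_i}|B|$ of the identity. We can therefore choose a gauge on $\partial O_i$ in which the tangential component of $A$ satisfies $\int_{\partial O_i}|A|\lesssim\int_{O_i}|B|$. This gauge extends to $\mathcal S$, because $SU(2)$ is simply connected. In this gauge, the closed curve $\hat n(\partial O_i)$ has length $O(l_i)$, where
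\[
l_i=\int_{\partial O_i}|P|+\eps^{-1}\int_{O_i}|B| .
\]
It bounds a signed area $O(\min(l_i^2,1))=O(l_i)$ on the unit sphere. We extend $\hat n$ to $O_i$ accordingly. The extended map has an integer degree.

Integrating \eqref{tHooft} over $\mathcal S\setminus O$ and using Stokes' formula, we get
\[
\operatorname{dist}\Big(\int_{\mathcal S\setminus O}\la\hat n,B\ra\cdot\nu,\ 4\pi\eps\mathbb Z\Big)\lesssim\eps\|P\|_{L^2}^2+\eps\int_\Gamma|P|+\int_O|B| .
\]
Finally, $\Psi=\hat n$ outside $\mathcal Z$, and $\int_{O\cup\mathcal Z}|B|\lesssim\|B\|_{L^2}\|v\|_{L^4}^2$. The lemma follows.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BLL} D. Bak, C. Lee, K. Lee, Low energy dynamics for BPS dyons, \emph{Phys. Rev. D} 57 (1998).
\bibitem{Bo} E. B. Bogomolny, The stability of classical solutions, \emph{Sov. J. Nucl. Phys.} 24 (1976).
\bibitem{Br} Y. Brenier, Convergence of the Vlasov-Poisson system to the incompressible Euler equations, \emph{Comm. Partial Differential Equations} 25 (2000).
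\bibitem{CPNS} S. Coleman, S. Parke, A. Neveu, C. M. Sommerfield, Can one dent a dyon?, \emph{Phys. Rev. D} 15 (1977).
\bibitem{CJ} J. E. Colliander, R. L. Jerrard, Vortex dynamics for the Ginzburg-Landau-Schr\"odinger equation, \emph{Int. Math. Res. Not.} (1998).
\bibitem{CzJ} M. Czubak, R. L. Jerrard, Topological defects in the abelian Higgs model, \emph{Comm. Pure Appl. Math.} 68 (2015).
\bibitem{EM} D. M. Eardley, V. Moncrief, The global existence of Yang-Mills-Higgs fields in 4-dimensional Minkowski space, I and II, \emph{Comm. Math. Phys.} 83 (1982).
\bibitem{FLS} J. Fischer, T. Laux, T. M. Simon, Convergence rates of the Allen-Cahn equation to mean curvature flow: a short proof based on relative entropies, \emph{SIAM J. Math. Anal.} 52 (2020).
\bibitem{Gr} D. Groisser, Integrality of the monopole number in $SU(2)$ Yang-Mills-Higgs theory on $\R^3$, \emph{Comm. Math. Phys.} 93 (1984).
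\bibitem{GS} S. Gustafson, I. M. Sigal, Effective dynamics of magnetic vortices, \emph{Adv. Math.} 199 (2006).
\bibitem{tH} G. 't Hooft, Magnetic monopoles in unified gauge theories, \emph{Nucl. Phys. B} 79 (1974).
\bibitem{JT} A. Jaffe, C. Taubes, \emph{Vortices and Monopoles}, Birkh\"auser, 1980.
\bibitem{Je1} R. L. Jerrard, Vortex dynamics for the Ginzburg-Landau wave equation, \emph{Calc. Var. Partial Differential Equations} 9 (1999).
\bibitem{Je2} R. L. Jerrard, Defects in semilinear wave equations and timelike minimal surfaces in Minkowski space, \emph{Anal. PDE} 4 (2011).
\bibitem{JZ} B. Julia, A. Zee, Poles with both magnetic and electric charges in non-Abelian gauge theory, \emph{Phys. Rev. D} 11 (1975).
\bibitem{Li} F.-H. Lin, Vortex dynamics for the nonlinear wave equation, \emph{Comm. Pure Appl. Math.} 52 (1999).
\bibitem{LS} E. Long, D. Stuart, Effective dynamics for solitons in the nonlinear Klein-Gordon-Maxwell system and the Lorentz force law, \emph{Rev. Math. Phys.} 21 (2009).
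\bibitem{Ma} N. S. Manton, The force between 't Hooft-Polyakov monopoles, \emph{Nucl. Phys. B} 126 (1977).
\bibitem{Po} A. M. Polyakov, Particle spectrum in quantum field theory, \emph{JETP Lett.} 20 (1974).
\bibitem{PS} M. K. Prasad, C. M. Sommerfield, Exact classical solution for the 't Hooft monopole and the Julia-Zee dyon, \emph{Phys. Rev. Lett.} 35 (1975).
\bibitem{Sa1} T. Salvi, Semi-classical limit for Klein-Gordon equation toward relativistic Euler equations via an adapted modulated energy method, arXiv:2407.08066.
\bibitem{Sa2} T. Salvi, Semi-classical limit of the massive Klein-Gordon-Maxwell system toward the relativistic Euler-Maxwell system via an adapted modulated energy method, arXiv preprint, February 2025.
\bibitem{St} D. Stuart, The geodesic approximation for the Yang-Mills-Higgs equations, \emph{Comm. Math. Phys.} 166 (1994).
\bibitem{Ta} C. H. Taubes, The existence of a non-minimal solution to the $SU(2)$ Yang-Mills-Higgs equations on $\R^3$, I and II, \emph{Comm. Math. Phys.} 86 (1982).
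\end{thebibliography}

\end{document}
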